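\documentclass[11pt,letterpaper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm}
\usepackage[noend]{algpseudocode}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ED}{\operatorname{ED}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ex}{\mathbb{E}}
\newcommand{\dd}{\mathinner{.\,.}}

\title{Almost-Optimal Sublinear-Time Pattern Matching with Edits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We study how quickly one can search a length-$n$ text for approximate occurrences of a length-$m$ pattern without reading either string in full. The \emph{$(k,K)$-gap pattern matching} problem asks to distinguish whether some substring of the text is within edit distance $k$ of the pattern, or all substrings are at distance more than $K$.

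For $k=0$, the Hamming-distance tester of [Jin and Kociumaka; FOCS~'25] solves this problem in time $\widetilde O(\sqrt{nm/K}+n/K)$. Much less is known once the occurrence may contain insertions and deletions. For a \emph{single} pair of strings, [Bringmann, Cassis, Fischer, and Kociumaka; SODA~'24] handle a subpolynomial gap $K/k$ in sublinear time, but repeating their algorithm along the text takes more than linear time.

We solve $(k,K)$-gap pattern matching in time $(\sqrt{nm/K}+n/K)\cdot n^{o(1)}$ whenever $K/k$ exceeds a subpolynomial threshold. For $n\ge 2m$ and $K\le m/20$, this is unconditionally optimal up to the $n^{o(1)}$ factor. The algorithm is non-adaptive and also reports the occurrences. As a by-product, we obtain a non-adaptive algorithm for gap edit distance whose running time $n^{1+o(1)}\sqrt k/K$ almost matches the query lower bound of [Goldenberg, Kociumaka, Krauthgamer, and Saha; FOCS~'22]. Their algorithm achieves this running time only for $K\ge k^{3/2}$.
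\end{abstract}

\section{Introduction}

A pattern that we look for in a genome or a document rarely appears there verbatim. The standard way to model this is \emph{pattern matching with edits}: Given a pattern $P$ of length $m$, a text $T$ of length $n\ge m$ and a threshold $k$, find the substrings of $T$ whose edit distance to $P$ is at most $k$. Sellers~\cite{Sel80} solved the problem in time $O(nm)$, and Landau and Vishkin~\cite{LV89} in time $O(nk)$. Later work achieved $O(n+k^4n/m)$~\cite{CH02}, then $\widetilde O(n+k^{3.5}n/m)$~\cite{CKW22}, and very recently $\widetilde O(n+k^3n/m)$~\cite{Koc26}.\footnote{The notation $\widetilde O(\cdot)$ suppresses factors $(\log n)^{O(1)}$, while $\widehat O(\cdot)$ and $\widehat\Theta(\cdot)$ suppress factors $n^{o(1)}$.} All of these algorithms read the whole text, which is unavoidable if the answer has to be exact.

In this paper we allow a subpolynomial approximation factor, and show that the time complexity then becomes $\widehat\Theta(\sqrt{nm/k}+n/k)$.

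\subsection{Previous Work}

Approximation was first used to remove the dependence on $k$. The distances between $P$ and all positions of $T$ can be approximated within a constant factor in time $\widetilde O(nm^{3/4})$~\cite{CDK19}, and within a factor $n^{o(1)}$ in time $\widehat O(n)$; see~\cite{AO12} and~\cite[Section~5]{BCFK24}. To go below linear time, one considers the \emph{$(k,K)$-gap} problem, in which the best match is promised to have distance at most $k$ or more than $K$.

Worst-case sublinear-time pattern matching has mainly been studied for the \emph{Hamming} distance. Chan, Golan, Kociumaka, Kopelowitz and Porat~\cite{CGKKP20} distinguish an exact occurrence from the absence of $K$-mismatch occurrences in time $\widetilde O((n^2m/K)^{1/3}+n/K)$. Jin and Kociumaka~\cite{JK25} improved this to $\widetilde O(\sqrt{nm/K}+n/K)$, which they showed to be near-optimal for $n=m+\Omega(m)$. Since edit distance is at most Hamming distance, these testers also solve our problem for $k=0$. Their guarantees do not extend to $k\ge1$, because one insertion can create $\Omega(m)$ mismatches. This raises the following question.
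\begin{center}
\emph{Question 1: Can pattern matching with edits be solved\\ in truly sublinear time with a subpolynomial gap?}
\end{center}

The analogous question for a single pair of length-$n$ strings is the \emph{gap edit distance} problem, whose study began with Batu et al.~\cite{BEK03}. Goldenberg, Kociumaka, Krauthgamer and Saha~\cite{GKKS22} proved that non-adaptive algorithms need $\Omega(n\sqrt k/K)$ queries. For polynomial gaps, they gave a non-adaptive algorithm running in time $\widetilde O(n\sqrt k/K+nk^2/K^2)$. For subpolynomial gaps, Bringmann, Cassis, Fischer and Nakos~\cite{BCFN22} achieved time $\widehat O(n/k+k^4)$ adaptively. Bringmann, Cassis, Fischer and Kociumaka~\cite{BCFK24} improved this to $\widehat O(n/k+k^2)$; we call theirs the \emph{BCFK algorithm}.

One can run any of these algorithms at evenly spaced positions of the text; see Table~\ref{tab}. For the BCFK algorithm the result is never sublinear, and for~\cite{GKKS22} it is sublinear only if the gap is polynomial and $K>m^{3/4}$. To our knowledge, Question~1 has therefore remained open, and so has its quantitative version.
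\begin{center}
\emph{Question 2: What is the time complexity of $(k,K)$-gap pattern matching with edits?}
\end{center}

\begin{table}[t]
\caption{Randomized algorithms for $(k,K)$-gap pattern matching with edits.}\label{tab}
\smallskip\centering\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{lll}
\toprule
Source & Running time & Assumptions\\
\midrule
Kociumaka~\cite{Koc26} & $\widetilde O(n+k^3n/m)$ & none (exact)\\
Andoni, Onak~\cite{AO12} & $\widehat O(n)$ & $K\ge k\cdot n^{o(1)}$\\
Chan et al.~\cite{CGKKP20} & $\widetilde O((n^2m/K)^{1/3}+n/K)$ & $k=0$\\
Jin, Kociumaka~\cite{JK25} & $\widetilde O(\sqrt{nm/K}+n/K)$ & $k=0$\\
\cite{GKKS22} at spacing $\Theta(K^{2/3})$ & $\widetilde O(nm/K^{4/3})$ & $K=\Omega(k^{3/2})$\\
\cite{BCFK24} at spacing $k$ & $\widehat O(nm/k^2+nk)$ & $K\ge k\cdot n^{o(1)}$\\
\emph{This work (Corollary~\ref{cor:pm})} & $\widehat O(\sqrt{nm/K}+n/K)$ & $K\ge k\cdot n^{o(1)}$\\
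\bottomrule
\end{tabular}
\end{table}

\subsection{Our Results}

We answer Question~1 positively. We also answer Question~2, up to subpolynomial factors, for $n\ge2m$ and all gaps above a subpolynomial threshold. Throughout the paper, let
\[\gamma:=2^{\sqrt{\log n\log\log n}}=n^{o(1)}.\]

Our main theorem compares all substrings of one string with all substrings of another at once. A \emph{window} of a string is a substring together with its position. Windows that stick out of the string are padded with a dummy symbol.

\begin{definition}[Proximity Graph]\label{def:prox}
Let $V$ be a set of equally long windows of two strings $X$ and $Y$. An \emph{$(a,a')$-proximity graph} on $V$ is an undirected graph with vertex set $V$ that has two properties.
\begin{itemize}
\item \emph{Completeness:} If an $X$-window and a $Y$-window have edit distance at most $a$, then they are connected by a path of at most two edges.
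\item \emph{Soundness:} Any two adjacent windows have edit distance at most $a'$.
\end{itemize}
\end{definition}

\begin{theorem}[Main Theorem]\label{thm:main}
There is a value $\Gamma=\gamma^{O(1)}$ such that the following holds. Let $X,Y$ be strings of length at most $n$, let $m\le\min(|X|,|Y|)$, and let $g\in[1\dd m]$ be a power of two. Let $V$ consist of the length-$m$ windows of $X$ and $Y$ that start at multiples of $g$ in $[0\dd|X|]$ and $[0\dd|Y|]$, respectively. There is a non-adaptive algorithm that, with high probability, computes a $(4(g-1),\Gamma(g-1))$-proximity graph on $V$ with $O(|V|)$ edges, in time
\[\left(\sqrt{\frac{|X|\,|Y|}{g}}+\frac{|X|+|Y|}{g}\right)\cdot\gamma^{O(1)}.\]
\end{theorem}

In the following corollaries, $c$ is a sufficiently large absolute constant, and the algorithms are non-adaptive and succeed with high probability. Taking $X=P$ and $Y=T$ gives our principal result.

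\begin{corollary}[Pattern Matching]\label{cor:pm}
Let $k\ge0$ and $1\le K\le m\le n$ satisfy $K\ge k\gamma^c$. Then $(k,K)$-gap pattern matching can be solved in time $(\sqrt{nm/K}+n/K)\cdot\gamma^{O(1)}$. In the same time, one can output a union of intervals that contains every position at which an occurrence with at most $k$ edits starts, and only positions at which an occurrence with at most $K$ edits starts.
\end{corollary}

This is truly sublinear for every $K\ge n^{\Omega(1)}$, and there is no additive $\operatorname{poly}(k)$ term. The bound is almost optimal even for adaptive algorithms and $k=0$. We verify this by adapting the corresponding Hamming-distance lower bound of~\cite{JK25}.

\begin{theorem}[Lower Bound]\label{thm:lower}
Let $n\ge2m$ and $1\le K\le m/20$. Every algorithm that solves $(0,K)$-gap pattern matching over the alphabet $[0\dd100n^2]$ with probability at least $2/3$ makes $\Omega(\sqrt{nm/K}+n/K)$ queries.
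\end{theorem}

Next, we obtain an almost-optimal running time for non-adaptive gap edit distance. This removes the term $nk^2/K^2$ from~\cite{GKKS22}, which dominates for $K<k^{3/2}$.

\begin{corollary}[Non-Adaptive Gap Edit Distance]\label{cor:ed}
Let $k\ge1$ and $k\gamma^c\le K\le n$. One can distinguish whether two length-$n$ strings have edit distance at most $k$ or more than $K$ in time $(n\sqrt k/K)\cdot\gamma^{O(1)}$.
\end{corollary}

Finally, the position of the match may be unknown in both strings.

\begin{corollary}[Common Substrings]\label{cor:common}
Let $k\ge0$ and $1\le K\le m\le n$ satisfy $K\ge k\gamma^c$. If two length-$n$ strings have length-$m$ substrings at edit distance at most $k$, then one can find such a pair of substrings at edit distance at most $K$ in time $(n/\sqrt K)\cdot\gamma^{O(1)}$.
\end{corollary}

\subsection{Technical Overview}

We start from the recursion that drives the BCFK algorithm~\cite[Section~3.2]{BCFK24}. It splits a pair of strings into pieces whose edit distances add up to the total. Then, for each \emph{level} $d=1,2,4,\dots$, it samples the pieces at a rate proportional to $d$, and runs a gap tester with threshold $d$ on the sample. Small thresholds are expensive to test, but they are needed on few pieces only. This is a level-wise form of precision sampling~\cite{IW05,AKO10}. What matters for us is that the recursive calls return only yes/no answers, and yes/no answers for many pairs can be stored together in a sparse graph.

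The BCFK algorithm finds its split points by matching non-periodic substrings, called breaks. This presupposes that the two strings are already aligned up to $\pm k$, which is not the case here. We instead cut every window into $b\approx\gamma$ equal pieces, and let every piece shift on its own, as in~\cite{AKO10}. Two further steps let us run the recursion on all pairs of windows simultaneously.

\paragraph{Step 1: Factoring the sampling rate.}
Suppose that a level asks for a rate-$p$ sample of the pieces. Different pairs of windows need different parts of the strings, and together they would need everything. We therefore sample regions of $X$ and of $Y$ independently, each at rate $\sqrt p$. For any fixed pair of windows, the pieces that survive on \emph{both} sides form a rate-$p$ sample. Birthday arguments of this kind are familiar from~\cite{BEK03,GKKS22,JK25}; we apply one at each level of the precision sampling. While the threshold drops from $k$ to $1$ along a branch of the recursion, the rates $p$ multiply to about $1/k$. Hence, we read about a $1/\sqrt k$ fraction of each string. If the strings have different lengths, we factor $p$ unevenly.

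\paragraph{Step 2: Combining the answers.}
Step~1 bounds the number of queries, but there are too many pairs of windows to inspect individually. Given a proximity graph on the pieces, we have to connect two windows whenever \emph{all} their sampled pieces are close in that graph. This is a proximity problem in a max-product of graph metrics. We solve it in time near-linear in the number of windows by combining Bourgain-type embeddings~\cite{Bou85,Mat96} with Indyk's separators for $\ell_\infty$~\cite{Ind01}. The idea of alternating between vectors and sparse graphs on substrings is due to Andoni and Onak~\cite{AO12}, who work in $\ell_1$ and read the whole input.

The point of using $\ell_\infty$ is that a conjunction of $b$ conditions costs only a polylogarithmic factor in the gap, and that the output is again a graph of linear size. Thus, the $\operatorname{poly}(b)$ overheads do not compound along the recursion. With recursion depth $\log_bn$, both the gap and the overhead in the running time are $b^{O(1)}(\log n)^{O(\log_bn)}=\gamma^{O(1)}$.

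\subsection{Open Questions}

Our results have two limitations that we would like to see removed.
\begin{enumerate}
\item Can the gap be made polylogarithmic, or even constant, in a comparable running time? Our recursion loses a factor $b$ once and a polylogarithmic factor in each step, so no choice of $b$ achieves this.
\item Can the factor $\gamma^{O(1)}$ in the running time be replaced by $\polylog(n)$, as in the case $k=0$?
\end{enumerate}

\subsection{Outline}

Section~\ref{sec:prelim} fixes notation. Section~\ref{sec:alg} presents the algorithm (Step~1) and proves Theorem~\ref{thm:main} and its corollaries. Section~\ref{sec:product} supplies the subroutine for Step~2, and Section~\ref{sec:lower} proves the lower bound.

\section{Preliminaries}\label{sec:prelim}

We write $[i\dd j]=\{i,\dots,j\}$ and $[i\dd j)=\{i,\dots,j-1\}$. Logarithms are binary, $1$ counts as a power of two, and $n$ is larger than a suitable constant. Graphs are undirected and unweighted, and $\dist_G$ denotes the distance in a graph $G$. A \emph{star} on a set joins one arbitrary element to all the others.

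\paragraph{Strings.}
Strings are indexed from $0$. We extend them in both directions by a dummy symbol that does not occur in the input, so that $X[x\dd x+\ell)$ is defined for all $x\in\Z$. This is the \emph{$X$-window} of length $\ell$ that \emph{starts} at $x$. Windows of different strings, or with different starts, are different objects even if they have the same content.

\paragraph{Edit Distance.}
The edit distance $\ED(U,W)$ is the least number of insertions, deletions and substitutions that turn $U$ into $W$. It is a metric, and we use the following standard properties.
\begin{itemize}
\item It is subadditive: $\ED(UU',WW')\le\ED(U,W)+\ED(U',W')$.
\item Every partition $U=U_1\cdots U_s$ has a counterpart $W=W_1\cdots W_s$ with $\sum_i\ED(U_i,W_i)=\ED(U,W)$.
\item We have $\ED(U,W)\ge\bigl||U|-|W|\bigr|$ and $\ED(W[i\dd j),W[i'\dd j'))\le|i-i'|+|j-j'|$.
\end{itemize}

\begin{fact}[Monotonicity, folklore]\label{fact:mono}
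If $|U|=|W|$ and $0\le i\le j\le|U|$, then $\ED(U[i\dd j),W[i\dd j))\le\ED(U,W)$.
\end{fact}
\begin{proof}
Cut $U$ at $i$ and $j$, and let the counterpart cut $W$ at $i'$ and $j'$. The first pair of parts costs at least $|i-i'|$, and the last pair at least $|j-j'|$. This pays for replacing $W[i'\dd j')$ by $W[i\dd j)$ in the middle pair.
\end{proof}

\begin{definition}[Gap Pattern Matching]
For a pattern $P$, a text $T$ of length $n$ and $y\in[0\dd n]$, let $\delta(y):=\min_{y'\in[y\dd n]}\ED(P,T[y\dd y'))$. The \emph{$(k,K)$-gap pattern matching} problem is to accept if $\min_y\delta(y)\le k$, and to reject if $\min_y\delta(y)>K$.
\end{definition}

\paragraph{Machine Model.}
We use the word RAM with random access to the input, where a word holds a position or a character. We assume that biased coins can be tossed in $\polylog(n)$ time; rounding the biases to $O(\log n)$ bits changes the failure probabilities negligibly. \emph{With high probability} means with probability $1-n^{-C}$ for any desired constant $C$. An algorithm is \emph{non-adaptive} if the positions it reads do not depend on the characters of the input.

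\section{Sublinear-Time Proximity Graphs}\label{sec:alg}

This section proves Theorem~\ref{thm:main}. It relies on the following subroutine, whose proof we postpone to Section~\ref{sec:product}.

\begin{lemma}[Product of Graphs]\label{lem:product}
There are an integer $\Lambda=O(\log^3n)$ and an algorithm \textsc{Product} with the following guarantee. The input consists of a set $V$, graphs $G_1,\dots,G_q$ with at most $M$ vertices and edges each, and maps $f_i\colon V\to V(G_i)$, where $|V|,q,M\le n^3$. The output is a graph $H$ on $V$ with $O(|V|)$ edges such that, with high probability, all $v,v'\in V$ satisfy:
\begin{enumerate}
\item If $\dist_{G_i}(f_i(v),f_i(v'))\le3$ for all $i$, then $\dist_H(v,v')\le2$.
\item If $v$ and $v'$ are adjacent in $H$, then $\dist_{G_i}(f_i(v),f_i(v'))\le\Lambda$ for all $i$.
\end{enumerate}
The running time is $(qM+(q+1)^2|V|+1)\polylog(n)$.
\end{lemma}

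Section~\ref{sec:pieces} relates the distance between two windows to the distances between their pieces. Section~\ref{sec:build} gives the recursive algorithm, and Section~\ref{sec:mainproof} derives our results from it. From now on, $b$ is the power of two in $[\gamma,2\gamma)$.

\subsection{Pieces and Levels}\label{sec:pieces}

Let $U$ be a window whose length $\ell$ is divisible by $b$. Its \emph{pieces} $U_0,\dots,U_{b-1}$ are the consecutive windows of length $\ell':=\ell/b$ that make up $U$. The first lemma says that, if two windows are close, then at each level only few pieces lack a close partner.

\begin{lemma}[Close Windows]\label{lem:close}
Let $g'\le g$ and $\ell\ge4bg$ be powers of two. Let $U$ be an $X$-window and $W$ a $Y$-window of length $\ell$, both starting at multiples of $g$, with $\ED(U,W)\le4(g-1)$. Call an index $i\in[0\dd b)$ \emph{$g'$-light} if there is a $Y$-window $W'$ of length $\ell'$ such that
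\begin{itemize}
\item $W'$ starts at a multiple of $g'$, at most $4g$ positions away from the start of $W_i$, and
\item $\ED(U_i,W')\le4(g'-1)$.
\end{itemize}
Then all but at most $4g/g'$ indices are $g'$-light. Moreover, all indices are $g$-light.
\end{lemma}
\begin{proof}
Since $g$ divides $\ell'$, all pieces start at multiples of $g$. The last claim thus follows from Fact~\ref{fact:mono} with $W'=W_i$.

For the first claim, let $W$ start at $y$. Choose $y=y_0\le\dots\le y_b=y+\ell$ such that the values $d_i:=\ED(U_i,Y[y_i\dd y_{i+1}))$ sum to $\ED(U,W)<4g$. At most $4g/g'$ indices have $d_i\ge g'$, so it suffices to show that every index with $d_i\le g'-1$ is $g'$-light.

Comparing lengths gives $|y_{i+1}-y_i-\ell'|\le d_i$ for all $i$, and hence $|y_i-(y+i\ell')|\le4g$. Let $z$ be $y_i$ rounded down to a multiple of $g'$, and let $W':=Y[z\dd z+\ell')$. As $y+i\ell'-4g$ is a multiple of $g'$, we still have $|z-(y+i\ell')|\le4g$. Finally,
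\[\ED(U_i,W')\le\ED(U_i,Y[y_i\dd y_i+\ell'))+2(g'-1)\le2d_i+2(g'-1)\le4(g'-1).\qedhere\]
\end{proof}

For the converse direction, we name the property that a single level can certify.

\begin{definition}[Similarity]
Two windows $U,W$ of length $\ell$ are \emph{$(r,\tau)$-similar} if at most $r$ indices $i\in[0\dd b)$ satisfy $\ED(U_i,W_i)>\tau$.
\end{definition}

\begin{lemma}[Similar Windows]\label{lem:similar}
Let $U,W$ be windows of length $\ell$.
\begin{enumerate}
\item If $U$ and $W$ are connected by a sequence of at most $\Lambda$ steps, each between $(r,\tau)$-similar windows, then they are $(\Lambda r,\Lambda\tau)$-similar.
\item Let $\tau_0\ge\dots\ge\tau_t\ge0$ and $r_0=0$. If $U,W$ are $(r_j,\tau_j)$-similar for all $j\in[0\dd t]$, then
\[\ED(U,W)\le b\tau_t+\sum_{j=1}^tr_j(\tau_{j-1}-\tau_j).\]
\end{enumerate}
\end{lemma}
\begin{proof}
At most $\Lambda r$ indices are exceptional in some step, and the triangle inequality applies to all other indices. This proves the first claim. For the second, let $e_i:=\ED(U_i,W_i)$. Since $e_i\le\tau_0$, we have $e_i\le\tau_t+\sum_{j\ge1:\,e_i>\tau_j}(\tau_{j-1}-\tau_j)$. Sum over $i$ and use subadditivity.
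\end{proof}

\subsection{Algorithm}\label{sec:build}

Fix a parameter $\theta\in[0,1]$, which divides the sampling rate between $X$ and $Y$. Also fix an integer $\lambda=\Theta(\log n)$ with a sufficiently large hidden constant; in particular, $\lambda\ge\log b+1$.

\paragraph{Algorithm Overview.}
A call of the procedure \textsc{Build} (Algorithm~\ref{alg}) receives a length $\ell=b^h$, a power of two $g\le\ell$, and finite sets $C_X,C_Y\subseteq\Z$ of \emph{cells}. Cell $a$ stands for the interval $[a\ell\dd(a+1)\ell)$. The call is responsible for the set $V=V(\ell,g,C_X,C_Y)$ that consists of
\begin{itemize}
\item the $X$-windows of length $\ell$ that start at a multiple of $g$ in a cell of $C_X$, and
\item the $Y$-windows of length $\ell$ that start at a multiple of $g$ in a cell of $C_Y$.
\end{itemize}
Thus, $|V|=(|C_X|+|C_Y|)\cdot\ell/g$.

Unless a base case applies, the call goes through the levels $j\in[0\dd t]$, where $t:=\log\min(g,b)$. Level $j$ uses the threshold and the rate
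\[g_j:=\frac{g}{2^j},\qquad p_j:=\begin{cases}1&\text{if }j=0,\\ g_j/(8g)&\text{if }j\ge1.\end{cases}\]
We sample cells of length $\ell'=\ell/b$ by their residues modulo $b$. For a set $C$ of cells and a set $A\subseteq\Z_b$ of residues, define
\[C[A]:=\{a'-1,\,a',\,a'+1\;:\;a\in C,\ a'\in[ab\dd ab+2b),\ a'\bmod b\in A\}.\]
The \emph{class} of a window in $V$ that starts at $x$ is $\lfloor x/\ell'\rfloor\bmod b$. For $u,v\in\Z_b$, let $V_{u,v}\subseteq V$ consist of the $X$-windows of class $u$ and the $Y$-windows of class $v$. Given samples $A_X,A_Y\subseteq\Z_b$, we compare the windows in $V_{u,v}$ on the pieces with indices in
\[I_{u,v}:=\{i\in[0\dd b)\;:\;(u+i)\bmod b\in A_X\text{ and }(v+i)\bmod b\in A_Y\}.\]

\begin{algorithm}[t]
\caption{}\label{alg}
\begin{algorithmic}[1]
\Procedure{Build}{$\ell,g,C_X,C_Y$}
\State $V\gets V(\ell,g,C_X,C_Y)$
\If{$g=1$}
\State Group $V$ by content, and \Return one star on each group\label{line:exact}
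\EndIf
\If{$\ell<4bg$}
\State \Return a star on $V$\label{line:star}
\EndIf
\For{$j=0,\dots,t$}
\State $H_j\gets$ the graph on $V$ without edges
\For{$\lambda$ independent rounds}
\State Sample $A_X\subseteq\Z_b$ at rate $p_j^{\theta}$ and $A_Y\subseteq\Z_b$ at rate $p_j^{1-\theta}$, all independently
\State $G'\gets\textsc{Build}(\ell/b,\,g_j,\,C_X[A_X],\,C_Y[A_Y])$
\State $G^+\gets G'$ plus all edges between $Y$-windows whose starts differ by at most $4g$
\ForAll{$u,v\in\Z_b$}
\State Run \textsc{Product} on $V_{u,v}$, with graph $G^+$ and map $U\mapsto U_i$ for each $i\in I_{u,v}$\label{line:inner}
\State Add the resulting edges to $H_j$
\EndFor
\EndFor
\EndFor
\State \Return the result of \textsc{Product} on $V$, with graphs $H_0,\dots,H_t$ and identity maps\label{line:outer}
\EndProcedure
\end{algorithmic}
\end{algorithm}

The next lemma shows that line~\ref{line:inner} is well defined and that it sees a sample of the right rate.

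\begin{lemma}[Shared Samples]\label{lem:sample}
Fix a round at level $j$ and classes $u,v\in\Z_b$.
\begin{enumerate}
\item The set $I_{u,v}$ contains each $i\in[0\dd b)$ independently with probability $p_j$.
\item Let $U\in V_{u,v}$ and $i\in I_{u,v}$. Consider a length-$\ell'$ window of the same string as $U$ that starts at a multiple of $g_j$, at most $4g$ positions away from the start of $U_i$. Every such window, including $U_i$ itself, is a vertex of $G'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Whether $i\in I_{u,v}$ depends on one coin for $A_X$ and one coin for $A_Y$, and different indices use different coins. Both coins succeed with probability $p_j^\theta p_j^{1-\theta}=p_j$.

For the second claim, suppose by symmetry that $U$ is an $X$-window, starting at $x$ in cell $a\in C_X$. Then $U_i$ starts at $x+i\ell'$, which is a multiple of $g$ and lies in the length-$\ell'$ cell $a':=\lfloor x/\ell'\rfloor+i$. We have $a'\in[ab\dd ab+2b)$ and $a'\equiv u+i\pmod b$, so $a'-1,a',a'+1\in C_X[A_X]$. Because $4g\le\ell'$, these three cells contain all positions within distance $4g$ of $x+i\ell'$.
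\end{proof}

\paragraph{Correctness and Running Time.}
Define $\Gamma_h:=8b\cdot(20\lambda^2\Lambda^3)^h$. If $b^h\le n$, then $h\le\sqrt{\log n/\log\log n}$. Hence, $(\log n)^{O(h)}=\gamma^{O(1)}$ and $\Gamma_h=\gamma^{O(1)}$. The \emph{load} of a call is
\[\Phi:=\frac{\ell\,|C_X|}{g^{\theta}}+\frac{\ell\,|C_Y|}{g^{1-\theta}},\qquad\text{so that }|V|\le\Phi.\]

\begin{lemma}\label{lem:build}
Let $g\le\ell=b^h\le n$, and suppose that all cells of $C_X$ and $C_Y$ lie in $[0\dd3n]$. Then a $(4(g-1),\Gamma_h(g-1))$-proximity graph on $V(\ell,g,C_X,C_Y)$, with a linear number of edges, can be computed non-adaptively and with high probability in time $(\Phi+1)\cdot\gamma^{O(1)}$.
\end{lemma}
\begin{proof}
We run \textsc{Build}. Each call makes at most $\lambda(t+1)\le\lambda^2$ recursive calls, and these satisfy $g_j\le g\le\ell'$, as required. The recursion has depth at most $h$, so there are $\gamma^{O(1)}$ calls. The cells of a recursive call lie within $2\ell$ positions of the cells of its parent, where $\ell$ is the parent's length. Therefore, every call has $O(n)$ windows, and the size restrictions of Lemma~\ref{lem:product} hold. Every call returns a graph with $O(|V|)$ edges.

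\paragraph{Good Events.}
Consider a call with $\ell=b^h$ that is not a base case, and set
\[\tau_j:=\Lambda\cdot\bigl(\Gamma_{h-1}(g_j-1)+8g\bigr),\qquad r_0:=0,\qquad r_j:=\lambda/p_j=8\lambda g/g_j\quad(j\ge1).\]
A \emph{close pair} consists of an $X$-window and a $Y$-window in $V$ at edit distance at most $4(g-1)$. We need three events.
\begin{enumerate}
\item[(E1)] All invocations of \textsc{Product} in this call succeed.
\item[(E2)] For every close pair, say of classes $u$ and $v$, and every level $j$, there is a round in which all indices in $I_{u,v}$ are $g_j$-light for that pair.
\item[(E3)] For every level $j$, every round, all $u,v\in\Z_b$, and all $U,W\in V_{u,v}$ that are not $(r_j,\tau_j)$-similar, some $i\in I_{u,v}$ satisfies $\ED(U_i,W_i)>\tau_j$.
\end{enumerate}
Condition on the arguments of the call. This fixes the sets $V_{u,v}$, the light indices, and the indices with $\ED(U_i,W_i)>\tau_j$, while the samples of the call are still fresh. At level $0$, every index is sampled and every index is light, so (E2) and (E3) hold surely. At a level $j\ge1$, Lemmas~\ref{lem:close} and~\ref{lem:sample} show that a round samples a non-light index with probability at most $p_j\cdot4g/g_j=1/2$. Thus, each requirement in (E2) fails with probability at most $2^{-\lambda}$. Each requirement in (E3) fails with probability at most $(1-p_j)^{r_j}\le e^{-\lambda}$. There are $n^{2+o(1)}$ requirements over all calls. Hence, with high probability, (E1)--(E3) hold in all calls.

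Assuming this, we prove by induction on $h$ that every call returns a $(4(g-1),\Gamma_h(g-1))$-proximity graph.

\paragraph{Base Cases.}
If $g=1$, which includes the case $h=0$, then line~\ref{line:exact} returns a $(0,0)$-proximity graph. If $g\ge2$ and $\ell<4bg$, then any two windows have edit distance at most $\ell<8b(g-1)\le\Gamma_h(g-1)$. So the star in line~\ref{line:star} is both complete and sound.

\paragraph{Completeness.}
Let $U,W$ be a close pair of classes $u,v$. Fix a level $j$, consider the round given by (E2), and let $i\in I_{u,v}$. As $i$ is $g_j$-light, there is a window $W'$ as in Lemma~\ref{lem:close}. By Lemma~\ref{lem:sample}, the windows $U_i$, $W_i$ and $W'$ are vertices of $G'$. The inductive hypothesis gives $\dist_{G'}(U_i,W')\le2$. Moreover, $W'$ is equal or adjacent to $W_i$ in $G^+$. Therefore, $\dist_{G^+}(U_i,W_i)\le3$ for all $i\in I_{u,v}$, and Lemma~\ref{lem:product} yields $\dist_{H_j}(U,W)\le2$. This holds at all levels, so $U$ and $W$ are also at distance at most $2$ in the graph returned in line~\ref{line:outer}.

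\paragraph{Soundness.}
Fix a round at level $j$. An edge of $G'$ joins windows at edit distance at most $\Gamma_{h-1}(g_j-1)$, by the inductive hypothesis. Any other edge of $G^+$ joins windows at edit distance at most $8g$. Suppose that line~\ref{line:inner} creates an edge between $U$ and $W$, which may be windows of the same string. By Lemma~\ref{lem:product} and the triangle inequality, $\ED(U_i,W_i)\le\tau_j$ for all $i\in I_{u,v}$. By (E3), it follows that every edge of $H_j$ joins $(r_j,\tau_j)$-similar windows.

Now let $U,W$ be adjacent in the returned graph. By Lemma~\ref{lem:product}, $\dist_{H_j}(U,W)\le\Lambda$ for all $j$. By the first part of Lemma~\ref{lem:similar}, the two windows are $(\Lambda r_j,\Lambda\tau_j)$-similar for all $j$. Note that $\tau_{j-1}-\tau_j=\Lambda\Gamma_{h-1}g_j$. Also, $b(g_t-1)\le g$, since $g_t=\max(1,g/b)$. The second part of Lemma~\ref{lem:similar} now gives
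\begin{align*}
\ED(U,W)&\le b\Lambda\tau_t+\sum_{j=1}^t\Lambda^2r_j(\tau_{j-1}-\tau_j)\\
&\le\Lambda^2(\Gamma_{h-1}+8b)\,g+8t\lambda\Lambda^3\Gamma_{h-1}\,g\\
&\le10\lambda^2\Lambda^3\Gamma_{h-1}\,g\;\le\;\Gamma_h(g-1).
\end{align*}
Here we used $8b\le\Gamma_{h-1}$, $t\le\lambda$ and $g\le2(g-1)$. This completes the induction.

\paragraph{Running Time.}
The input is accessed only in line~\ref{line:exact}. There we read the $2\ell$ characters that begin at each cell, which is $2|V|$ characters in total. We then group equal windows in time $|V|\polylog(n)$ by naming substrings of doubling lengths~\cite{KMR72}.

In a call that is not a base case, each graph $G^+$ has $O(b)$ edges per vertex on average, because $g/g_j\le b$. Each graph $H_j$ has $O(\lambda b|V|)$ edges, because every window belongs to $b$ of the sets $V_{u,v}$. By Lemma~\ref{lem:product}, the work of a call is at most $b^4\polylog(n)$ times one plus the number of windows in this call and in its children. The total time is therefore at most $S\cdot b^4\polylog(n)$, where $S$ is the sum of $\Phi+1$ over all calls.

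Consider a call of load $\Phi$ and one of its recursive calls at level $j$. We have $|C_X[A_X]|\le6|A_X||C_X|$, $\Ex|A_X|=bp_j^\theta$ and $p_j\le g_j/g$. Hence,
\[\Ex\left[\frac{\ell'\,|C_X[A_X]|}{g_j^\theta}\right]\le6\ell\,|C_X|\left(\frac{p_j}{g_j}\right)^{\theta}\le\frac{6\ell\,|C_X|}{g^\theta}.\]
The same holds for $Y$ with exponent $1-\theta$. So the recursive call has expected load at most $6\Phi$. In terms of the load $\Phi$ of the initial call, we obtain
\[\Ex[S]\le S_0:=(\Phi+1)\sum_{i=0}^h(6\lambda^2)^i=(\Phi+1)\cdot\gamma^{O(1)}.\]

Finally, the arguments of all calls depend only on the sampled residues, so the algorithm is non-adaptive. To make the time bound worst-case, we generate all arguments before reading the input, and start over as soon as $S$ exceeds $2S_0$. By Markov's inequality, each attempt succeeds with probability at least $1/2$. Thus, $O(\log n)$ attempts suffice with high probability, and conditioning on success at most doubles the error probability.
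\end{proof}

\subsection{Main Theorem}\label{sec:mainproof}

It remains to choose $\theta$ and to handle lengths that are not powers of $b$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Set $\Gamma:=b\Lambda\Gamma_{\lfloor\log_bn\rfloor}+1=\gamma^{O(1)}$, and let $\ell=b^h$ satisfy $\ell\le m<b\ell$. If $g>\ell$, then $m<bg\le\Gamma(g-1)$, and a star on $V$ suffices. So assume that $g\le\ell$.

Apply Lemma~\ref{lem:build} with $C_X=[0\dd\lfloor2|X|/\ell\rfloor]$ and $C_Y=[0\dd\lfloor2|Y|/\ell\rfloor]$, and let $G$ be the resulting graph. The load is at most $3|X|/g^\theta+3|Y|/g^{1-\theta}$. To choose $\theta$, suppose that $|X|\le|Y|$; the other case is symmetric. If $|X|\le|Y|/g$, then $\theta=0$ gives load $O(|Y|/g)$. Otherwise, choose $\theta$ with $g^\theta=\sqrt{g|X|/|Y|}\in[1,g]$, which gives load $O(\sqrt{|X||Y|/g})$.

Let $q:=\lfloor m/\ell\rfloor<b$ and $o^*:=g\lfloor(m-\ell)/g\rfloor$, and consider the offsets $0,\ell,\dots,(q-1)\ell$ and $o^*$. For each offset $o$, the map $U\mapsto U[o\dd o+\ell)$ sends $V$ to vertices of $G$. We return the result of \textsc{Product} on $V$ with these maps into $G$.

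Completeness follows from Fact~\ref{fact:mono}, the completeness of $G$, and Lemma~\ref{lem:product}. For soundness, let $U,W$ be adjacent in the output. At each offset, their length-$\ell$ subwindows have edit distance at most $\Lambda\Gamma_h(g-1)$. Partition $[0\dd m)$ into $q$ intervals of length $\ell$, the interval $[q\ell\dd o^*+\ell)$, and at most $g-1$ remaining positions. The interval $[q\ell\dd o^*+\ell)$ is contained in $[o^*\dd o^*+\ell)$. So subadditivity and Fact~\ref{fact:mono} give
\[\ED(U,W)\le(q+1)\Lambda\Gamma_h(g-1)+(g-1)\le\Gamma(g-1).\qedhere\]
\end{proof}

For the corollaries, we take $c$ large enough that $\gamma^c\ge4\Gamma+4$.

\begin{proof}[Proof of Corollary~\ref{cor:pm}]
Let $g$ be the largest power of two with $(2\Gamma+2)g\le K$, or $g=1$ if there is none. In both cases,
\begin{equation}\label{eq:g}
g>\frac{K}{4\Gamma+4}\ge k\qquad\text{and}\qquad(2\Gamma+2)(g-1)\le K.
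\end{equation}
Apply Theorem~\ref{thm:main} to $X=P$ and $Y=T$. The pattern is the $X$-window starting at $0$. For each $Y$-window at graph distance at most $2$ from it, say starting at $z$, report the interval $[z\dd z+g)\cap[0\dd n]$. Accept if anything is reported. By~\eqref{eq:g}, the running time is as claimed.

Let $y\in[0\dd n]$ and $z:=g\lfloor y/g\rfloor$. If $\delta(y)\le k$, then the occurrence has length within $k$ of $m$, so $\ED(P,T[y\dd y+m))\le2k$. Hence, $\ED(P,T[z\dd z+m))\le2k+2(g-1)\le4(g-1)$, and $y$ is reported. Conversely, if $y$ is reported, then $\ED(P,T[y\dd y+m))\le2\Gamma(g-1)+2(g-1)\le K$. Removing trailing dummy symbols from this window does not increase its distance to $P$, since they match nothing in $P$. Thus, $\delta(y)\le K$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ed}]
We use the reduction to aligned blocks from~\cite{AO12,GKKS22}. Appending the same suffix to both strings $X,Y$ preserves their edit distance, so assume that $n$ is a power of two. Let $g$ be the power of two in $(k,2k]$, and let $\tau:=2\Gamma g\le K$. Call a dyadic interval $J\subseteq[0\dd n)$ \emph{bad} if $\ED(X[J],Y[J])>\tau$; in particular, $|J|>\tau$. To \emph{test} an interval $J$ with $|J|>\tau$, we apply Theorem~\ref{thm:main} to $X[J]$ and $Y[J]$ with $m=|J|$, and check that the two windows starting at $0$ are at graph distance at most $2$. This takes time $\gamma^{O(1)}|J|/\sqrt k$. Bad intervals fail the test. If $\ED(X,Y)\le k$, then all intervals pass it, by Fact~\ref{fact:mono}.

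Suppose that $\ED(X,Y)>K$. The maximal dyadic intervals that are not bad partition $[0\dd n)$, and each of them has a bad parent. By subadditivity, there are more than $K/(2\tau)$ bad intervals. At most $K/(4\tau)$ dyadic intervals are longer than $8n\tau/K$. Hence, for some length $\ell\in(\tau,8n\tau/K]$, at least $K/(4\tau\log n)$ of the $n/\ell$ dyadic intervals of length $\ell$ are bad.

For each dyadic length $\ell$ in this range, we test $\Theta(n\tau\log^2n/(K\ell))$ uniformly random dyadic intervals of length $\ell$, and reject if a test fails. This is correct with high probability. The tested intervals have total length $O(n\tau\log^3n/K)$, so the running time is $(n\sqrt k/K)\cdot\gamma^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:common}]
Apply Theorem~\ref{thm:main} to the given strings $X,Y$, with $g$ as in~\eqref{eq:g}. By one multi-source breadth-first search, find an $X$-window and a $Y$-window, both free of dummy symbols, at graph distance at most $2$. Their edit distance is at most $2\Gamma(g-1)\le K$.

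To see that such a pair exists, let $\ED(X[x\dd x+m),Y[y\dd y+m))\le k$. Write $a:=x\bmod g$ and $a':=y\bmod g$, and assume $a\le a'$ by symmetry. Extend both substrings to the left by $a$ characters, and truncate them to length $m$. By subadditivity and Fact~\ref{fact:mono}, the distance is now at most $k+a$. Then shift the second substring to the left by another $a'-a$ positions. The resulting windows start at multiples of $g$, contain no dummy symbols, and have distance at most $k+2a'\le4(g-1)$.
\end{proof}

\section{Products of Graphs}\label{sec:product}

In this section we prove Lemma~\ref{lem:product}. Both ingredients are versions of known constructions. We include the proofs because we need these particular bounds on size and time. The first ingredient is the embedding by distances to random sets, due to Bourgain~\cite{Bou85} and, for $\ell_\infty$, to Matou\v{s}ek~\cite{Mat96}.

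\begin{lemma}[From Graphs to Vectors]\label{lem:embed}
Let $G$ be a graph with at most $M\le n^3$ vertices and edges, let $D\in[1\dd n]$, and let $s:=\lceil3\log n\rceil+1$. In time $M\polylog(n)$, one can compute a map $\varphi\colon V(G)\to\Z^{O(\log^2n)}$ such that, with high probability, all vertices $v,v'$ satisfy:
\begin{enumerate}
\item If $\dist_G(v,v')\le3$, then $\|\varphi(v)-\varphi(v')\|_\infty\le1$.
\item If $\dist_G(v,v')>6s(D+1)$, then $\|\varphi(v)-\varphi(v')\|_\infty>D$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\rho:=3(D+1)$. For each $j\in[1\dd s+1]$, sample $\Theta(\log n)$ vertex sets $Z$ at rate $2^{-j}$. Each set contributes the coordinate $\lfloor\min(\dist_G(v,Z),s\rho)/3\rfloor$, which is computed for all $v$ by one breadth-first search. The first property is immediate.

Suppose that $\dist_G(v,v')>2s\rho$. For $i\in[0\dd s]$, let $B_i$ be the closed ball of radius $i\rho$ around $v$ if $i$ is even, and around $v'$ if $i$ is odd. Consecutive balls are disjoint. Since $|B_0|=1$ and $|B_s|<2^s$, some $i<s$ satisfies $|B_{i+1}|\le2|B_i|$. One of our rates $p$ lies in $[1/(4|B_i|),1/(2|B_i|)]$. A set sampled at this rate hits $B_i$ with probability at least $1-e^{-1/4}$. Independently, it misses $B_{i+1}$ with probability at least $(1-p)^{1/p}\ge1/4$. If both happen, the coordinate is at most $i(D+1)$ at one of $v,v'$, and at least $(i+1)(D+1)$ at the other. With high probability this occurs for one of the sampled sets, and a union bound over all pairs finishes the proof.
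\end{proof}

The second ingredient follows Indyk~\cite{Ind01}: A point set in $\ell_\infty$ either has a small ball that contains half of it, or it can be cut along one coordinate while duplicating few points.

\begin{lemma}[From Vectors to Clusters]\label{lem:cover}
There is an integer $D=O(\log^2n)$ such that the following holds. Given $N\le n^3$ not necessarily distinct points in $\Z^d$, where $1\le d\le n^4$, one can compute clusters of total size $O(N)$ in time $Nd^2\polylog(n)$. Every cluster has $\ell_\infty$-diameter at most $D$, and any two points at $\ell_\infty$-distance at most $1$ share a cluster.
\end{lemma}
\begin{proof}
Let $\varepsilon:=1/\log n$, $R:=\lceil\log_{1+\varepsilon}(2n^4)\rceil=O(\log^2n)$ and $D:=2R+2$. We process a nonempty set $A$ of $a$ points recursively. Let $\mu$ be its coordinate-wise median, so that in each coordinate at most $a/2$ points lie strictly on either side of $\mu$.

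\emph{Case 1: At least $a/2$ points are within distance $R$ of $\mu$.} Output the points within distance $R+1$ of $\mu$ as a cluster, and recurse on the points at distance more than $R$. Two points at distance at most $1$ either both lie in the cluster or both go to the recursive call.

\emph{Case 2: Otherwise.} For a coordinate $i$ and a sign $\sigma\in\{-1,1\}$, consider the sets $A_s:=\{x\in A:\sigma(x_i-\mu_i)>s\}$. By the pigeonhole principle, we can choose $i$ and $\sigma$ so that $|A_R|\ge a/(4d)$. Since $|A_0|\le a/2$ and $(1+\varepsilon)^R\ge2d$, some $s\in[0\dd R)$ satisfies $|A_s|\le(1+\varepsilon)|A_{s+1}|$. Recurse on $A_s$ and on $A\setminus A_{s+1}$. Consider two points at distance at most $1$. If one of them lies in $A_{s+1}$, then both lie in $A_s$. Otherwise, both lie in $A\setminus A_{s+1}$.

It remains to bound size and time. Let $w(a):=a(1+\varepsilon)^{\log a}$ and $w(0):=0$, so that $a\le w(a)\le e^3a$ for $a\le n^3$. In Case~2, the bound $|A_s|\le a/2$ implies
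\[w(|A_s|)+w(a-|A_{s+1}|)\le\left(\frac{|A_s|}{1+\varepsilon}+a-|A_{s+1}|\right)(1+\varepsilon)^{\log a}\le w(a).\]
In Case~1, the cluster has size at most $w(a)$, and the recursive call has weight at most $w(a)/2$. By induction, the clusters have total size at most $2w(N)=O(N)$. Likewise, the sets at any one recursion depth have total size at most $w(N)$, so processing them takes time $Nd\polylog(n)$. Every recursive call is on at most $(1-1/(4d))a$ points, so the depth is $O(d\log n)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:product}]
If $q=0$, return a star on $V$. Otherwise, take $D$ from Lemma~\ref{lem:cover}, and apply Lemma~\ref{lem:embed} to each $G_i$ to obtain a map $\varphi_i$. Set $\Lambda:=6s(D+1)=O(\log^3n)$, with $s$ as in that lemma. Represent $v\in V$ by the concatenation of $\varphi_1(f_1(v)),\dots,\varphi_q(f_q(v))$, which has dimension $O(q\log^2n)$. Apply Lemma~\ref{lem:cover} to these points, and let $H$ consist of one star on each cluster.

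If the images of $v,v'$ are at distance at most $3$ in every $G_i$, then their points are at distance at most $1$. So they share a cluster, and $\dist_H(v,v')\le2$. If $v,v'$ are adjacent in $H$, then their points are at distance at most $D$. So their images are at distance at most $\Lambda$ in every $G_i$. The bounds on the number of edges and on the time follow from the two lemmas.
\end{proof}

\section{Lower Bound}\label{sec:lower}

We use a birthday argument on sparse random strings, in the spirit of~\cite{BEK03,JK25}. The large alphabet ensures that the negative instances are far in edit distance, and not just in Hamming distance.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Let $p:=20K/m\le1$. In the \emph{independent} distribution, all characters of $P$ and $T$ are independent. Each is $0$ with probability $1-p$, and otherwise uniform in $[1\dd100n^2]$. In the \emph{planted} distribution, we additionally pick a uniform $s\in[0\dd n-m]$ and overwrite $T[s\dd s+m)$ with $P$.

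A planted instance always has an exact occurrence. In an independent instance, $P$ has at most $K$ nonzero characters with probability at most $20K/(19K)^2<0.06$, by Chebyshev's inequality. The probability that some nonzero symbol occurs in both strings is at most $0.01$. If neither happens, then every substring of $T$ is at edit distance more than $K$ from $P$. So the acceptance probabilities of a correct algorithm under the two distributions differ by at least $\frac23-\frac13-0.07>\frac14$.

Suppose that the algorithm makes at most $Q$ queries, without repetitions. We couple two runs that use the same internal coins. Draw an independent instance $(P,T)$ and a shift $s$, and call the positions $P[i]$ and $T[s+i]$ \emph{partners}. The first run gets its answers from $(P,T)$. So does the second run, except that a query whose partner was queried earlier receives the partner's answer. The second run is distributed exactly as a run on a planted instance.

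The runs can diverge only if the first run queries two partners with different characters, at least one of which is then nonzero. Let $F$ be the number of pairs $(i,j)$ such that the first run queries $P[i]$ and $T[j]$ and at least one of them is nonzero. The first run is independent of $s$, so the runs diverge with probability at most $\Ex[F]/(n-m+1)\le2\Ex[F]/n$. Hence, $\Ex[F]\ge n/8$.

Let $Z$ be the number of nonzero answers in the first run, and let $Z_P$ be the number of nonzero characters of $P$. Each new answer is nonzero with probability $p$, so $\Ex[Z]\le pQ$. Also, $\Ex[Z_P]=pm$. From $F\le ZQ$ we get $pQ^2\ge n/8$, that is, $Q=\Omega(\sqrt{nm/K})$. From $F\le Z_PQ+Zm$ we get $2pmQ\ge n/8$, that is, $Q=\Omega(n/K)$.
\end{proof}

\end{document}
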